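\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\RCD}{\mathsf{RCD}^{*}}
\newcommand{\ve}{\varepsilon}
\newcommand{\f}{\varphi}
\newcommand{\D}{\mathcal{D}}

\begin{document}
\title[A CAT(0) inequality in $\RCD$-spaces]{A CAT(0) inequality along geodesics\\ under the Riemannian curvature-dimension condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that in an $\RCD(K,N)$ space, $N<\infty$, short interior segments of minimizing geodesics satisfy the CAT(0) inequality up to a factor $1-\ve$, for triangles of arbitrarily small height. In the mean, the inequality is an almost equality on balls of every radius. This gives a converse to the Abresch--Gromoll inequality, with the optimal exponent and an asymptotically optimal constant.

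We also obtain an optimal quantitative form of the non-branching of transport rays in the Monge problem: geodesics with duality gap at most $h$ that meet at an interior time can separate only by $C\sqrt h$.
\end{abstract}

\maketitle

\section{Introduction}

Let $(X,d,m)$ satisfy $\RCD(K,N)$ with $K\in\R$ and $1<N<\infty$. Geodesics are always minimizing and have unit speed. Given three points $p=\gamma_a$, $x=\gamma_t$, $q=\gamma_c$ of a geodesic, with $a<t<c$, put $\lambda=(t-a)/(c-a)$ and
\begin{equation}\label{E:E}
E(z):=(1-\lambda)\,d(z,p)^2+\lambda\, d(z,q)^2-\lambda(1-\lambda)\,d(p,q)^2 .
\end{equation}
This function measures how much is lost in going from $p$ to $q$ through $z$. In Euclidean space $E(z)=d(z,x)^2$, and the inequality
\begin{equation}\label{E:CAT}
E(z)\geq d(z,x)^2
\end{equation}
is the one defining CAT(0) spaces. It is the strongest natural way of saying that geodesics do not branch, and it expresses an \emph{upper} bound on the sectional curvature. We show that a \emph{lower} bound on the Ricci curvature forces \eqref{E:CAT}, up to a factor close to one, on the interior of every geodesic.

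We first recall what is known about branching. Rajala and Sturm \cite{RS} proved that $L^2$-optimal plans between absolutely continuous measures use only non-branching geodesics. Cavalletti \cite{Cav} proved that $d$-cyclically monotone sets do not branch outside a set of measure zero. From this he obtained the solution of the Monge problem, and his theorem underlies the localization method of \cite{CM}. The null sets were removed by Deng \cite{Deng}, who showed that no geodesic branches by extending the work of Colding and Naber \cite{CN}. A compactness argument then shows that almost minimizing curves are close to an extendable geodesic, but it gives no rate. For other geodesic-by-geodesic statements, under bounds on a Hessian, see \cite{OAI}.

The classical estimates on thin triangles go in the opposite direction. The Abresch--Gromoll inequality \cite{AG,GMo} bounds the excess from above by the power $N/(N-1)$ of the height. In \cite{CN,Deng} its average on a ball of radius $r$ is bounded by $Cr^2$. The almost splitting theorem \cite{CC,Gsplit} gives $|E(z)-d(z,x)^2|\le \ve\, d(p,q)^2$ near a long geodesic. This does not detect the height once $d(z,x)^2<\ve\, d(p,q)^2$, which is the range where branching would be seen.

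\subsection{The results}
The first theorem holds at all heights. To our knowledge it is new also for smooth Riemannian manifolds.

\begin{theorem}\label{T:1}
For every $\ve\in(0,1)$ there is $\delta=\delta(\ve,N)>0$ with the following property. Let $(X,d,m)$ satisfy $\RCD(K,N)$, let $\gamma:[-L,L]\to X$ be a geodesic with $KL^2\geq-1$, and let $-\delta L\le a<t<c\le\delta L$. Then, with the notation of \eqref{E:E},
\begin{equation}\label{E:main1}
E(z)\geq(1-\ve)\,d(z,x)^2\qquad\text{for every }z\in X,
\end{equation}
and
\begin{equation}\label{E:main2}
\frac1{m(B_r(x))}\int_{B_r(x)}\big|E(z)-d(z,x)^2\big|\,m(dz)\le\ve r^2\qquad\text{for every }r>0 .
\end{equation}
\end{theorem}

There is no non-collapsing assumption, and $\gamma$ may lie in the singular set. By \eqref{E:main2}, the constant in \eqref{E:main1} is asymptotically optimal along every geodesic of every space.

For segments that are not short, the exponent survives.

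\begin{corollary}[Reverse Abresch--Gromoll inequality]\label{C:AG}
Let $\gamma:[-L,L]\to X$ be a geodesic with $KL^2\geq-1$, and let $\eta\in(0,1)$. Let $p=\gamma_a$ and $q=\gamma_c$, with $a<c$ and $|a|,|c|\le(1-\eta)L$. Then for every $z\ne p,q$
\[
d(p,z)+d(z,q)-d(p,q)\ \geq\ \kappa\ \operatorname{dist}\big(z,\gamma([a,c])\big)^2\Big(\frac1{d(p,z)}+\frac1{d(q,z)}\Big),
\]
where $\kappa=\kappa(N,\eta)>0$. If $|a|,|c|\le\delta(\ve,N)L$, one can take $\kappa=(1-\ve)/2$.
\end{corollary}

The value $1/2$ is the Euclidean one. Antipodal points on a sphere show that the corollary fails for $\eta=0$.

The second theorem concerns the Monge problem. Let $\f$ be $1$-Lipschitz, for instance a Kantorovich potential. The \emph{duality gap} of a geodesic $\gamma:[-L,L]\to X$ is
\[
G_\f(\gamma):=d(\gamma_{-L},\gamma_L)-\f(\gamma_{-L})+\f(\gamma_L)\geq0 .
\]
It vanishes exactly when $\gamma$ is contained in a transport ray of $\f$.

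\begin{theorem}\label{T:2}
Let $\gamma,\sigma:[-L,L]\to X$ be geodesics, with $KL^2\geq-1$, and let $\f$ be $1$-Lipschitz.
\begin{enumerate}
\item If $\eta\in(0,1)$ and $|s|,|t|\le(1-\eta)L$, then
\[
d(\gamma_t,\sigma_t)\le C(N,\eta)\Big(d(\gamma_s,\sigma_s)+\sqrt{|t-s|\,\big(G_\f(\gamma)+G_\f(\sigma)\big)}\Big).
\]
\item For every $\ve>0$ there is $\delta=\delta(\ve,N)>0$ such that, if both gaps vanish and $|s|,|t|\le\delta L$, then $d(\gamma_t,\sigma_t)\le(1+\ve)\,d(\gamma_s,\sigma_s)$.
\end{enumerate}
\end{theorem}

In particular, if $\sup|\f-\psi|\le h$, a ray of $\f$ and a ray of $\psi$ with the same midpoint stay within $C\sqrt{hL}$ of each other away from their ends. The exponent is optimal already in the plane. The case of zero gaps is a form of Mather's shortening lemma \cite{Ma}. With $\f=-d(\gamma_{-L},\cdot)$ it contains Deng's theorem, which we do not use.

The strategy is the following. We replace each point of a curve by the heat kernel centered at it. The Bakry--\'Emery inequality shows that, along a curve of small gap, the kernel is approximately transported by $-\nabla\f$. A convex one-homogeneous integral of two densities is invariant under a common transport, so no derivative of $\nabla\f$ has to be estimated. We choose the integral so that it reproduces the distance between the two centers with the sharp constant.

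The regularization of distance functions by the heat flow comes from \cite{CN}. The use of gradient estimates to control curves of heat kernels comes from \cite{Ku,GMa}.

The method has limits. It gives no explicit value of $\delta(\ve,N)$, and the converse of \eqref{E:main1} is obtained only in the mean. It also needs a linear heat flow, so it says nothing about general $\mathsf{CD}(K,N)$ spaces.

\section{$\RCD$ spaces}\label{S:rcd}

We refer to \cite{AGS,AGMR,EKS} for the definitions. All our statements are scale invariant, so from now on $L=1$ and $K=-1$. The letter $C$ denotes constants depending only on $N$, and further dependences are shown by subscripts.

We assume $\operatorname{supp}m=X$. Then $X$ is proper and geodesic, and
\begin{equation}\label{E:doub}
m(B_R(x))\le C(R/r)^Ne^{CR}\,m(B_r(x)),\qquad 0<r\le R .
\end{equation}
Put $V_\tau(x):=m(B_{\sqrt\tau}(x))$ and $d_o:=d(o,\cdot)$. For $\tau\le1$, \eqref{E:doub} gives
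\begin{equation}\label{E:V}
|\log V_\tau(x)-\log V_\tau(y)|\le C\big(1+d(x,y)/\sqrt\tau\big).
\end{equation}

For a locally Lipschitz $f$, we write $|\nabla f|$ for the local Lipschitz constant. It agrees $m$-a.e.\ with the minimal weak upper gradient \cite{Ch}, hence it comes $m$-a.e.\ from a scalar product $\langle\nabla f,\nabla g\rangle$. An a.e.\ bound of $|\nabla f|$ by a continuous function holds everywhere. Let $\mathcal L$ be the class of locally Lipschitz $f$ such that $f$ and $|\nabla f|$ have polynomial growth.

We write $P_\tau$ for the heat flow and $p_\tau$ for its kernel, which is symmetric and has mass one. We use four known results.

\begin{theorem}\label{T:known}
Let $\tau,\ve\in(0,1]$.
\begin{enumerate}
\item \textup{(\cite{JLZ})} For all $x,y\in X$,
\[
C_\ve^{-1}e^{-\frac{d(x,y)^2}{(4-\ve)\tau}}\le V_\tau(x)\,p_\tau(x,y)\le C_\ve\, e^{-\frac{d(x,y)^2}{(4+\ve)\tau}} .
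\]
\item \textup{(\cite{Ham,JZ})} If $u\in L^2(m)$ and $0<u\le A$, then $m$-a.e.
\[
\tau|\nabla\log P_\tau u|^2\le(1+2\tau)\log(A/P_\tau u).
\]
\item \textup{(\cite{AGS,AGMR})} If $f$ is Lipschitz with bounded support, then at every point
\[
|\nabla P_\tau f|^2\le e^{2\tau}P_\tau\big(|\nabla f|^2\big).
\]
\item \textup{(\cite{Glap})} For every $o\in X$, $\Delta d_o^2\le C(1+d_o)\,m$ in the sense of measures.
\end{enumerate}
\end{theorem}

By (1) and \eqref{E:doub}, the kernel integrates functions of polynomial growth locally uniformly, and $P_\tau d_x^2(x)\le C\tau$. Multiplying by cut-off functions, one sees that (3) holds for all $f\in\mathcal L$, and that (4) can be tested against the kernel.

\begin{lemma}\label{L:heat}
If $0<\tau\le\ve/2\le 1/2$, then
\begin{gather}
\sqrt\tau\,|\nabla\log p_\tau(y,\cdot)|(x)\le(1+\ve)\frac{d(x,y)}{2\sqrt\tau}+C_\ve,\label{E:loggrad}\\
|\nabla p_\tau(y,\cdot)|(x)\le\frac{C}{\sqrt\tau\,V_\tau(x)}\,e^{-d(x,y)^2/(6\tau)}.\label{E:grad}
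\end{gather}
If $\tau,\eta\in(0,1]$, then
\begin{equation}\label{E:lap}
P_\tau d_o^2\le d_o^2+C\tau(1+d_o),\qquad P_\tau d_o\le\max\{d_o,\eta\}+C\tau/\eta .
\end{equation}
\end{lemma}

\begin{proof}
Let $\ve'=\ve/10$. Apply (2), at time $(1-\ve')\tau$, to $u=p_{\ve'\tau}(y,\cdot)\le C_\ve/V_\tau(y)$. Together with the lower bound in (1), this gives
\[
(1-\ve')\,\tau|\nabla\log p_\tau(y,\cdot)|^2\le(1+2\tau)\Big(\frac{d_y^2}{(4-\ve')\tau}+C_\ve\Big),
\]
and \eqref{E:loggrad} follows. Multiplying by the upper bound in (1), with $\ve=1$ in both estimates, we get \eqref{E:grad}.

By (4), $\partial_\tau P_\tau d_o^2\le C(1+P_\tau d_o)\le C(1+d_o)$, which is the first inequality in \eqref{E:lap}. The second follows from $P_\tau d_o\le(P_\tau d_o^2)^{1/2}$.
\end{proof}

\section{Curves and heat kernels}

In this section and the next, $b:X\to\R$ is a fixed $1$-Lipschitz function.

\begin{definition}
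The \emph{deficit} of a Lipschitz curve $\sigma:[-1,1]\to X$ is
\[
\D(\sigma):=\frac12\int_{-1}^1|\dot\sigma_t|^2\,dt+1-b(\sigma_1)+b(\sigma_{-1}).
\]
For $\tau\in(0,1]$ and a.e.\ $t$ we also put
\[
\theta^\tau_\sigma(t):=\frac{e^{2\tau}}2|\dot\sigma_t|^2+\frac12-\frac d{dt}P_\tau b(\sigma_t).
\]
\end{definition}

If $\sigma$ is a geodesic and $b=-\f$, then $\D(\sigma)=G_\f(\sigma)$. Let $\mathcal A(\sigma):=\frac12\int_{-1}^1|\dot\sigma_t|^2dt$. Since $b(\sigma_1)-b(\sigma_{-1})\le2\sqrt{\mathcal A(\sigma)}$, we have
\begin{equation}\label{E:action}
\big(\sqrt{\mathcal A(\sigma)}-1\big)^2\le\D(\sigma).
\end{equation}

The next lemma says that $\theta^\tau_\sigma$ controls the failure of $p_\tau(\sigma_t,\cdot)$ to be transported by $\nabla b$.

\begin{lemma}\label{L:drift}
Let $t$ be a time at which $|\dot\sigma_t|$ and $\frac d{dt}P_\tau b(\sigma_t)$ exist. Then $\theta^\tau_\sigma(t)\geq0$. Moreover, for every $f\in\mathcal L$, every limit point $\Lambda$, as $h\to0$, of $\big(P_\tau f(\sigma_{t+h})-P_\tau f(\sigma_t)\big)/h$ satisfies
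\[
\big|\Lambda-P_\tau\langle\nabla b,\nabla f\rangle(\sigma_t)\big|\le\sqrt{2\theta_\sigma^\tau(t)\,P_\tau\big(|\nabla f|^2\big)(\sigma_t)} .
\]
\end{lemma}

\begin{proof}
Let $k\in\R$ and apply Theorem \ref{T:known}(3) to $b+kf$. With all terms evaluated at $\sigma_t$,
\begin{align*}
\frac d{dt}P_\tau b(\sigma_t)+k\Lambda&\le e^\tau|\dot\sigma_t|\,\big(P_\tau|\nabla(b+kf)|^2\big)^{1/2}\\
&\le\frac{e^{2\tau}}2|\dot\sigma_t|^2+\frac12+kP_\tau\langle\nabla b,\nabla f\rangle+\frac{k^2}2P_\tau|\nabla f|^2 .
\end{align*}
Take $k=0$ for the first claim, and optimize in $k$ for the second.
\end{proof}

\begin{lemma}\label{L:deficit}
For $\eta\in(0,1)$ and $\tau\in(0,1]$,
\[
\int_{-1+\eta}^{1-\eta}\theta^\tau_\sigma\,dt\le(1+C\tau)\,\D(\sigma)+C\tau/\eta .
\]
\end{lemma}

\begin{proof}
Let $A_1,A_2,A_3$ be the integrals of $\frac12|\dot\sigma|^2$ over $[-1,-1+\eta]$, $[-1+\eta,1-\eta]$ and $[1-\eta,1]$. We have $b\le b(\sigma_{-1})+d_{\sigma_{-1}}$ and $d(\sigma_{-1},\sigma_{-1+\eta})\le A_1+\eta/2$. So \eqref{E:lap}, with $\eta/2$ in place of $\eta$, gives
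\[
P_\tau b(\sigma_{-1+\eta})\le b(\sigma_{-1})+A_1+\eta/2+C\tau/\eta .
\]
In the same way $P_\tau b(\sigma_{1-\eta})\geq b(\sigma_1)-A_3-\eta/2-C\tau/\eta$. The integral in the statement is therefore at most $\D(\sigma)+(e^{2\tau}-1)A_2+C\tau/\eta$. Finally $A_2\le2+2\D(\sigma)$ by \eqref{E:action}.
\end{proof}

\section{The distance between two curves}

The following estimate is the core of the paper. Put $d_R:=\min\{d,R\}$.

\begin{proposition}\label{P:two}
For every $\ve\in(0,1)$ there is $M=M(\ve,N)\geq1/\ve$ with the following property. Let $R\in(0,1]$ and $\tau=(R/M)^2$. Let $\sigma,\gamma:[-1,1]\to X$ be Lipschitz curves, and let $t_0<t_1$. Then
\[
\big|d_R(\sigma_{t_1},\gamma_{t_1})-d_R(\sigma_{t_0},\gamma_{t_0})\big|
\le\ve R+(1+\ve)\int_{t_0}^{t_1}\!\sqrt{2\theta^\tau_\sigma}\,dt+C_\ve\int_{t_0}^{t_1}\!\sqrt{2\theta^\tau_\gamma}\,dt .
\]
\end{proposition}

\begin{proof}
It is enough to prove the claim for $\ve\le1/2$, with $6\ve$ in place of $\ve$ on the right. We take $M\geq2/\ve$, so that $\tau\le\ve/2$, and we increase $M$ during the proof. No constant in Step 1 depends on $M$.

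{\it Step 1.} Fix $t$ and put
\[
\alpha=p_\tau(\gamma_t,\cdot),\qquad\beta=p_\tau(\sigma_t,\cdot),\qquad\rho=\beta/\alpha,\qquad\ell=\log\rho,
\]
\[
D=\frac{d(\sigma_t,\gamma_t)}{\sqrt\tau},\qquad\xi=\frac{d(\sigma_t,\cdot)}{\sqrt\tau},\qquad Y=2\sqrt{\max\{\ell,0\}} .
\]
Note that $|d(\gamma_t,\cdot)/\sqrt\tau-D|\le\xi$ and $\int(1+\xi)^2\beta\,dm\le C$. By Theorem \ref{T:known}(1) and \eqref{E:V}, for every $\ve'\in(0,1]$,
\[
|4\ell-D^2|\le C\ve'D^2+C(D\xi+\xi^2+D)+C_{\ve'} .
\]
Choosing $\ve'$ small and using Young's inequality, we get $|4\ell-D^2|\le\ve^2D^2+C_\ve(1+\xi)^2$. Hence
\begin{equation}\label{E:Y}
|Y-D|\le\ve D+C_\ve(1+\xi).
\end{equation}
From \eqref{E:loggrad} and \eqref{E:Y},
\[
\sqrt\tau\,|\nabla\ell|\le(1+\ve)\frac D2+C_\ve(1+\xi)\le(1+4\ve)\frac Y2+C_\ve(1+\xi).
\]
Where $Y>0$ we have $\nabla Y=2\nabla\ell/Y$. Therefore
\begin{equation}\label{E:gradY}
\sqrt\tau\,|\nabla Y|\le1+4\ve+\frac{C_\ve(1+\xi)}M\qquad\text{on }\{Y\geq\ve M\}.
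\end{equation}

{\it Step 2.} For $u\in\R$, let $g(u)$ be the truncation of $2\sqrt{\max\{u,0\}}$ to the interval $[\ve M,M]$. The function $g$ is non-decreasing, and it is $1$-Lipschitz because $\ve M\geq2$. Define
\[
\Phi(r):=\int_0^rg(\log u)\,du,\qquad J(t):=\int_X\alpha\,\Phi(\beta/\alpha)\,dm .
\]
Since $\Phi(\rho)/\rho=\int_0^\infty g(\ell-u)e^{-u}du$, we have $|\Phi(\rho)/\rho-g(\ell)|\le1$. By \eqref{E:Y}, treating the cases $D\le M$ and $D>M$ separately,
\[
|g(\ell)-\min\{D,M\}|\le2\ve M+C_\ve(1+\xi).
\]
Integrating against $\beta$ and taking $M$ large, we obtain
\begin{equation}\label{E:J}
\big|\sqrt\tau\,J(t)-d_R(\sigma_t,\gamma_t)\big|\le3\ve R .
\end{equation}

{\it Step 3.} The function $(\alpha,\beta)\mapsto\alpha\Phi(\beta/\alpha)$ is convex and $C^1$ on $(0,\infty)^2$. Its partial derivatives with respect to $\beta$ and $\alpha$ are
\[
f_1=\Phi'(\rho)=g(\ell),\qquad f_2=\Phi(\rho)-\rho\,\Phi'(\rho).
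\]
Both are bounded Lipschitz functions of $\ell$, constant for $\rho\geq e^{M^2/4}$. In particular, for fixed $t$, they belong to $\mathcal L$. The chain rule gives the identity
\begin{equation}\label{E:cancel}
\beta\,\nabla f_1+\alpha\,\nabla f_2=0\qquad m\text{-a.e.}
\end{equation}
By \eqref{E:gradY} and \eqref{E:cancel}, for $M$ large,
\begin{equation}\label{E:energy}
\tau\int|\nabla f_1|^2\beta\,dm\le(1+5\ve)^2,\qquad\int|\nabla f_2|^2\alpha\,dm\le e^{M^2/4}\int|\nabla f_1|^2\beta\,dm .
\end{equation}
This fixes $M$.

By \eqref{E:grad}, the map $y\mapsto p_\tau(y,\cdot)$ is Lipschitz into $L^1(m)$, so $J$ is Lipschitz. Let $t$ be a time at which $J$ is differentiable and Lemma \ref{L:drift} applies to both curves. Keep $f_1,f_2$ frozen at that time. By convexity, for $h$ of either sign,
\[
J(t+h)-J(t)\geq P_\tau f_1(\sigma_{t+h})-P_\tau f_1(\sigma_t)+P_\tau f_2(\gamma_{t+h})-P_\tau f_2(\gamma_t).
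\]
Divide by $h$, let $h\downarrow0$ and $h\uparrow0$, and apply Lemma \ref{L:drift} to each curve. The two terms containing $\nabla b$ add up to
\[
\int\langle\nabla b,\beta\nabla f_1+\alpha\nabla f_2\rangle\,dm=0 .
\]
Hence, by \eqref{E:energy},
\[
\sqrt\tau\,|J'(t)|\le(1+5\ve)\Big(\sqrt{2\theta_\sigma^\tau(t)}+e^{M^2/8}\sqrt{2\theta^\tau_\gamma(t)}\Big).
\]
Integrating in $t$ and using \eqref{E:J} gives the claim.
\end{proof}

\section{Structure of almost $d$-monotone sets}

We prove the first part of Theorem \ref{T:2} for arbitrary Lipschitz curves.

\begin{theorem}\label{T:curves}
Let $b$ be $1$-Lipschitz, let $\sigma,\gamma:[-1,1]\to X$ be Lipschitz curves, and let $\eta\in(0,1)$. If $|s|,|t|\le1-\eta$, then
\[
d(\sigma_t,\gamma_t)\le C_\eta\Big(d(\sigma_s,\gamma_s)+\sqrt{|t-s|\,\big(\D(\sigma)+\D(\gamma)\big)}\Big).
\]
\end{theorem}

\begin{proof}
Write $r(t)=d(\sigma_t,\gamma_t)$ and $\D=\D(\sigma)+\D(\gamma)$. We claim that there is $\delta_0=\delta_0(N,\eta)>0$ such that
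\begin{equation}\label{E:step}
r(t)\le2r(s)+C_\eta\sqrt{|t-s|\,\D}\qquad\text{whenever }|t-s|\le\delta_0 .
\end{equation}
If $0<r(t)\le1$, apply Proposition \ref{P:two} with $\ve=1/4$ and $R=r(t)$. The Cauchy--Schwarz inequality and Lemma \ref{L:deficit} give
\[
R\le r(s)+R/4+C_\eta\sqrt{|t-s|}\,\big(\sqrt\D+R\big),
\]
which implies \eqref{E:step} for small $\delta_0$. If $r(t)>1$, we bound the lengths of the two curves between $s$ and $t$ by \eqref{E:action}. This gives
\[
r(t)\le r(s)+C\sqrt{|t-s|}\,\big(1+\sqrt\D\big)\le r(s)+C\sqrt{|t-s|}\,\big(r(t)+\sqrt\D\big),
\]
and again \eqref{E:step} follows. The theorem is obtained by iterating \eqref{E:step} over $\lceil2/\delta_0\rceil$ equal intervals.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:2}]
Part (1) is Theorem \ref{T:curves} with $b=-\f$. For part (2), let $R=d(\sigma_t,\gamma_t)$. If $R>1$, then $d(\sigma_s,\gamma_s)\geq R-4\delta\geq(1-4\delta)R$. If $0<R\le1$, Proposition \ref{P:two} and Lemma \ref{L:deficit} give
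\[
R\le d(\sigma_s,\gamma_s)+\ve R+C_\ve\sqrt\delta\,R .
\]
Since $\ve$ is arbitrary, the claim follows in both cases.
\end{proof}

\section{The comparison inequality}

From now on $\gamma:[-1,1]\to X$ is a geodesic and $b=d(\gamma_{-1},\cdot)$, so that $\D(\gamma)=0$.

\begin{proof}[Proof of \eqref{E:main1}]
Let $\ve>0$ be small. It suffices to obtain the factor $1-C\ve$. Put $R=d(z,x)$. If $R>1$, then $E(z)\geq(R-2\delta)^2-\delta^2\geq(1-\ve)R^2$ for small $\delta$. So assume $0<R\le1$, and let $\tau=(R/M)^2\le\ve^2R^2$ be as in Proposition \ref{P:two}.

Put $s_1=t-a$, $s_2=c-t$ and $s=s_1+s_2$. Let $\sigma$ coincide with $\gamma$ outside $[a,c]$. On $[a,t]$ and on $[t,c]$, let it follow at constant speed a shortest path from $p$ to $z$ and one from $z$ to $q$. Then
\begin{equation}\label{E:DE}
\D(\sigma)=\frac{d(p,z)^2}{2s_1}+\frac{d(z,q)^2}{2s_2}-\frac s2,\qquad E(z)=\frac{2s_1s_2}s\,\D(\sigma).
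\end{equation}
Let $\Theta_1$ and $\Theta_2$ be the integrals of $\theta^\tau_\sigma$ over $[a,t]$ and $[t,c]$. By Lemma \ref{L:deficit} with $\eta=1/2$,
\[
\Theta_1+\Theta_2\le(1+C\tau)\D(\sigma)+C\tau,\qquad\int_a^c\theta^\tau_\gamma\,dt\le C\tau .
\]
The two curves coincide at times $a$ and $c$, and are at distance $R$ at time $t$. Proposition \ref{P:two} thus gives, for $i=1,2$,
\[
R\le\ve R+(1+\ve)\sqrt{2s_i\Theta_i}+C_\ve\sqrt\delta\,R .
\]
If $C_\ve\sqrt\delta\le\ve$, we deduce $2s_i\Theta_i\geq(1-6\ve)R^2$. Therefore
\[
(1-6\ve)R^2\le\frac{s_2}s\,2s_1\Theta_1+\frac{s_1}s\,2s_2\Theta_2=\frac{2s_1s_2}s(\Theta_1+\Theta_2)\le(1+C\ve^2)E(z)+C\ve^2R^2 .
\]
The claim follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:AG}]
Write $d_1=d(p,z)$, $d_2=d(q,z)$ and $s=d(p,q)$. Let $e=d_1+d_2-s$, and let $h$ be the distance from $z$ to $\gamma([a,c])$.

Let $\sigma$ coincide with $\gamma$ outside $[a,c]$. On $[a,c]$, let it run at the constant speed $(s+e)/s$ along a broken geodesic through $z$. It reaches $z$ at the time $t=a+\lambda s$, where $\lambda=d_1/(d_1+d_2)$, and $\D(\sigma)=e+e^2/(2s)$. Hence
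\[
(t-a)\,\D(\sigma)\le d_1e,\qquad(c-t)\,\D(\sigma)\le d_2e .
\]
Theorem \ref{T:curves}, applied starting from the times $a$ and $c$, gives $h^2\le C_\eta\, e\min\{d_1,d_2\}$. This is the first claim.

For the same value of $\lambda$,
\[
E(z)=\lambda(1-\lambda)\,e\,(2s+e)\le\frac{2e\,d_1d_2}{d_1+d_2},
\]
so the second claim follows from \eqref{E:main1}.
\end{proof}

\section{Equality in the mean}

For \eqref{E:main2} we need an upper bound on $E$. Let
\[
e_0:=d(\gamma_{-1},\cdot)+d(\gamma_1,\cdot)-2\geq0 .
\]
By \eqref{E:lap},
\begin{equation}\label{E:e0}
P_\tau e_0\le e_0+C\tau\qquad\text{on }B_{1/2}(\gamma_0).
\end{equation}
If $|t|,r\le1/10$, then \eqref{E:e0} at the point $\gamma_t$ and the Gaussian lower bound show that the mean of $e_0$ on $B_{3r}(\gamma_t)$ is at most $Cr^2$; this is the averaged excess estimate of \cite{CN}. By \eqref{E:doub}, for $\vartheta\in(0,1)$ and $z\in B_{2r}(\gamma_t)$,
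\begin{equation}\label{E:good}
\text{there is }y\in B_{\vartheta r}(z)\text{ with }e_0(y)\le C_\vartheta r^2 .
\end{equation}

For $p=\gamma_a$ and $t>a$, define
\[
w_t:=\frac{d_p^2}{2(t-a)}+\frac{t-a}2-b+b(p).
\]
Then $w_t\in\mathcal L$ and $w_t\geq0$. Since $|\nabla d_p|=|\nabla b|=1$ a.e.,
\begin{equation}\label{E:HJ}
\partial_tw_t+\langle\nabla b,\nabla w_t\rangle+\tfrac12|\nabla w_t|^2=0\qquad m\text{-a.e.}
\end{equation}

\begin{lemma}\label{L:upper}
For every $\ve\in(0,1/4]$ and $\Lambda>0$ there is $\delta=\delta(\ve,\Lambda,N)>0$ with the following property. Let $-\delta\le a<t_1\le\delta$, $s=t_1-a$, $0<r\le2\delta/\ve$ and $\tau=(\ve r)^2$. If $y\in B_{2r}(\gamma_{t_1})$ and $e_0(y)\le\Lambda r^2$, then
\[
2s\,P_\tau w_{t_1}(y)\le d(y,\gamma_{t_1})^2+C\ve r^2 .
\]
\end{lemma}

\begin{proof}
We take $\delta$ so small that $\delta,r\le1/10$.

{\it Step 1.} Put $W(t,\cdot)=P_\tau w_t$ and $H(t,\cdot)=P_\tau(|\nabla w_t|^2)$. By \eqref{E:HJ} and Lemma \ref{L:drift}, along any Lipschitz curve $\sigma$ and for a.e.\ $t>a$,
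\begin{equation}\label{E:decay}
\frac d{dt}W(t,\sigma_t)\le-\frac H2+\sqrt{2\theta^\tau_\sigma H}\le-\frac{1-\ve}2H(t,\sigma_t)+\frac{\theta^\tau_\sigma(t)}\ve .
\end{equation}
Let $t_0=a+\ve s$. From \eqref{E:lap} and $b\geq2-d_{\gamma_1}$ we get
\begin{equation}\label{E:start}
W(t_0,\gamma_{t_0})\le\frac{C\tau}{\ve s}.
\end{equation}
Both estimates also hold with $r^2$ in place of $\tau$. Integrate that version of \eqref{E:decay} along $\gamma$, and use $w_t\geq0$ and Lemma \ref{L:deficit}. This yields
\begin{equation}\label{E:A}
\int_{t_0}^{t_1}A(t)\,dt\le\frac{C_\ve r^2}s,\qquad\text{where }A(t):=P_{r^2}\big(|\nabla w_t|^2\big)(\gamma_t).
\end{equation}
By \eqref{E:grad}, \eqref{E:doub} and the Gaussian lower bound, for every $z\in X$ we have $|\nabla p_\tau(z,\cdot)|\le C_\ve r^{-1}p_{r^2}(\gamma_t,z)$ on $B_{5r}(\gamma_t)$. Hence
\begin{equation}\label{E:osc}
|\nabla H(t,\cdot)|\le C_\ve A(t)/r\qquad\text{on }B_{5r}(\gamma_t).
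\end{equation}

{\it Step 2.} Let $k\geq7$ be an integer, to be chosen, and let $l=d(y,\gamma_{t_1})$. Divide a geodesic from $\gamma_{t_1}$ to $y$ into $k$ equal parts, and move the inner division points by at most $r/k^2$ using \eqref{E:good}. We obtain points $y_0=\gamma_{t_1},y_1,\dots,y_k=y$ with
\[
d(y_{i-1},y_i)\le l/k+2r/k^2,\qquad e_0(y_i)\le C_{k,\Lambda}r^2 .
\]
Let $\sigma^0=\gamma$. For $i\geq1$, let $\sigma^i$ go from $\gamma_{-1}$ to $y_i$ during $[-1,t_1]$, and from $y_i$ to $\gamma_1$ during $[t_1,1]$, along shortest paths at constant speed. As $d(y_i,\gamma_{t_1})\le3r$, a direct computation gives
\[
\D(\sigma^i)\le e_0(y_i)+Cr^2\le C_{k,\Lambda}r^2 .
\]
Apply Proposition \ref{P:two} to $\sigma^{i-1}$ and $\sigma^i$, with $k^{-2}$ in place of $\ve$ and with $R=4r$. By Lemma \ref{L:deficit}, the two integrals contribute at most $C_{k,\Lambda}\sqrt\delta\,r$. So, if $\delta$ is small in terms of $k$ and $\Lambda$,
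\[
d(\sigma^{i-1}_t,\sigma^i_t)\le\omega:=\frac{l+7r/k}k\qquad\text{for all }t\in[a,t_1].
\]
In particular $d(\sigma^i_t,\gamma_t)\le3r$.

{\it Step 3.} Divide $[t_0,t_1]$ into consecutive intervals $I_1,\dots,I_k$ of length $s'=(1-\ve)s/k$. For $t\in I_i$, let $H_i(t)$ be the maximum of $H(t,\cdot)$ on the closed ball of center $\sigma_t^{i-1}$ and radius $\omega$. By \eqref{E:osc}, on this ball
\[
H(t,\cdot)\geq H_i(t)-C_\ve A(t)/k .
\]
Choose $u_i\in I_i$ with $s'H_i(u_i)\le\int_{I_i}H_i\,dt$. During $I_i$ we follow $\sigma^{i-1}$ until time $u_i$, jump to $\sigma^i$, and then follow $\sigma^i$. By Theorem \ref{T:known}(3), the jump increases $W$ by at most
\[
e^\tau\omega\sqrt{H_i(u_i)}\le\frac{e^{2\tau}\omega^2}{2(1-\ve)s'}+\frac{1-\ve}2\int_{I_i}H_i\,dt .
\]
By \eqref{E:decay}, the rest of the motion increases $W$ by at most
\[
-\frac{1-\ve}2\int_{I_i}H_i\,dt+\frac{C_\ve}k\int_{I_i}A\,dt+\frac1\ve\int_{I_i}\big(\theta^\tau_{\sigma^{i-1}}+\theta^\tau_{\sigma^i}\big)dt .
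\]
The integrals of $H_i$ cancel. Summing over $i$, and using \eqref{E:start}, \eqref{E:A} and Lemma \ref{L:deficit}, we find
\[
2s\,W(t_1,y)\le C\ve r^2+\frac{e^{2\tau}(l+7r/k)^2}{(1-\ve)^2}+\frac{C_\ve r^2}k+C_{\ve,k,\Lambda}\,\delta r^2 .
\]
Choosing first $k$ large and then $\delta$ small proves the lemma.
\end{proof}

\begin{proof}[Proof of \eqref{E:main2}]
It suffices to obtain the bound $C\ve r^2$ for $\ve\le1/4$. On $B_r(x)$ the triangle inequality gives $|E-d_x^2|\le C\delta(r+\delta)$. So we may assume $r\le2\delta/\ve$. Put $\tau=(\ve r)^2$.

Let $s_1=t-a$ and $s_2=c-t$. Let $w^1=w_t$, and let $w^2$ be the analogous function for the reversed geodesic, with $q$ and $s_2$ in place of $p$ and $s_1$. Expanding the definitions, as in \eqref{E:DE},
\[
E=(1-\lambda)\,2s_1w^1+\lambda\,2s_2w^2+\frac{2s_1s_2}{s_1+s_2}\,e_0 .
\]
The last coefficient is at most $\delta$.

Let $\{z_j\}$ be a maximal $\ve r$-separated subset of $B_r(x)$. By \eqref{E:good} there are points $y_j\in B_{\ve r}(z_j)$ with $e_0(y_j)\le C_\ve r^2$. Lemma \ref{L:upper}, applied to $w^1$ and to $w^2$, and \eqref{E:e0} give, for small $\delta$,
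\[
P_\tau E(y_j)\le d(y_j,x)^2+C\ve r^2 .
\]
On the other hand $P_\tau d_x\geq d_x-C\sqrt\tau$, so $P_\tau d_x^2(y_j)\geq d(y_j,x)^2-C\ve r^2$. Hence $F:=E-(1-\ve)d_x^2$ satisfies
\[
P_\tau F(y_j)\le C\ve r^2 .
\]
By \eqref{E:main1} we have $F\geq0$ on $X$. The Gaussian lower bound and \eqref{E:doub} then give
\[
\int_{B_r(x)}F\,dm\le\sum_j\int_{B_{\ve r}(z_j)}F\,dm\le C\sum_jm(B_{\ve r}(z_j))\,P_\tau F(y_j)\le C\ve r^2\,m(B_r(x)).
\]
Since $|E-d_x^2|\le F+\ve r^2$ on $B_r(x)$, this completes the proof of Theorem \ref{T:1}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AG} U.~Abresch and D.~Gromoll. On complete manifolds with nonnegative Ricci curvature. \emph{J. Amer. Math. Soc.}, 3:355--374, 1990.

\bibitem{AGMR} L.~Ambrosio, N.~Gigli, A.~Mondino, and T.~Rajala. Riemannian Ricci curvature lower bounds in metric measure spaces with $\sigma$-finite measure. \emph{Trans. Amer. Math. Soc.}, 367:4661--4701, 2015.

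\bibitem{AGS} L.~Ambrosio, N.~Gigli, and G.~Savar\'e. Metric measure spaces with Riemannian Ricci curvature bounded from below. \emph{Duke Math. J.}, 163:1405--1490, 2014.

\bibitem{Cav} F.~Cavalletti. Monge problem in metric measure spaces with Riemannian curvature-dimension condition. \emph{Nonlinear Anal.}, 99:136--151, 2014.

\bibitem{CM} F.~Cavalletti and A.~Mondino. Sharp and rigid isoperimetric inequalities in metric-measure spaces with lower Ricci curvature bounds. \emph{Invent. Math.}, 208:803--849, 2017.

\bibitem{Ch} J.~Cheeger. Differentiability of Lipschitz functions on metric measure spaces. \emph{Geom. Funct. Anal.}, 9:428--517, 1999.

\bibitem{CC} J.~Cheeger and T.~H. Colding. Lower bounds on Ricci curvature and the almost rigidity of warped products. \emph{Ann. of Math.}, 144:189--237, 1996.

\bibitem{CN} T.~H. Colding and A.~Naber. Sharp H\"older continuity of tangent cones for spaces with a lower Ricci curvature bound and applications. \emph{Ann. of Math.}, 176:1173--1229, 2012.

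\bibitem{Deng} Q.~Deng. H\"older continuity of tangent cones in RCD$(K,N)$ spaces and applications to nonbranching. \emph{Geom. Topol.}, 29:1037--1114, 2025.

\bibitem{EKS} M.~Erbar, K.~Kuwada, and K.-T. Sturm. On the equivalence of the entropic curvature-dimension condition and Bochner's inequality on metric measure spaces. \emph{Invent. Math.}, 201:993--1071, 2015.

\bibitem{Gsplit} N.~Gigli. The splitting theorem in non-smooth context. arXiv:1302.5555, 2013.

\bibitem{Glap} N.~Gigli. On the differential structure of metric measure spaces and applications. \emph{Mem. Amer. Math. Soc.}, 236(1113), 2015.

\bibitem{GMa} N.~Gigli and C.~Mantegazza. A flow tangent to the Ricci flow via heat kernels and mass transport. \emph{Adv. Math.}, 250:74--104, 2014.

\bibitem{GMo} N.~Gigli and S.~Mosconi. The Abresch--Gromoll inequality in a non-smooth setting. \emph{Discrete Contin. Dyn. Syst.}, 34:1481--1509, 2014.

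\bibitem{Ham} R.~S. Hamilton. A matrix Harnack estimate for the heat equation. \emph{Comm. Anal. Geom.}, 1:113--126, 1993.

\bibitem{JLZ} R.~Jiang, H.~Li, and H.~Zhang. Heat kernel bounds on metric measure spaces and some applications. \emph{Potential Anal.}, 44:601--627, 2016.

\bibitem{JZ} R.~Jiang and H.~Zhang. Hamilton's gradient estimates and a monotonicity formula for heat flows on metric measure spaces. \emph{Nonlinear Anal.}, 131:32--47, 2016.

\bibitem{Ku} K.~Kuwada. Duality on gradient estimates and Wasserstein controls. \emph{J. Funct. Anal.}, 258:3758--3774, 2010.

\bibitem{Ma} J.~N. Mather. Action minimizing invariant measures for positive definite Lagrangian systems. \emph{Math. Z.}, 207:169--207, 1991.

\bibitem{OAI} OpenAI. Weak Hessian bounds along every geodesic in RCD spaces. Preprint, github.com/openai/math, 2026.

\bibitem{RS} T.~Rajala and K.-T. Sturm. Non-branching geodesics and optimal maps in strong $\mathsf{CD}(K,\infty)$-spaces. \emph{Calc. Var. Partial Differential Equations}, 50:831--846, 2014.

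\end{thebibliography}
\end{document}
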